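# Learning functions of polynomially many halfspaces in subexponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alman, Patel and Servedio learn any Boolean function of $k$ halfspaces over $\mathbb R^n$, under any distribution, in time $2^{\sqrt n(\log n)^{O(k)}}$. We reduce the time to $2^{\tilde O(k^3\sqrt n)}$, and to $2^{\tilde O(k^{3/2}\sqrt n)}$ for intersections of $k\le n$ halfspaces. On the Boolean cube we learn intersections of $k$ halfspaces with arbitrary weights in time $\mathrm{poly}(k)\,2^{O(\sqrt{n\log n\log k})}$. None of these results assumes a margin.

## 1. Introduction

A halfspace is a function $h(x)=\operatorname{sign}(w\cdot x-w_0)\in\{-1,1\}$, where $\operatorname{sign}(0)=1$. We study distribution-free PAC learning from random examples, with unrestricted hypotheses. All running times omit a factor $\mathrm{poly}(1/\varepsilon,\log(1/\delta))$ for error $\varepsilon$ and confidence $1-\delta$. Throughout, $n\ge2$.

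### Previous results

Alman, Patel and Servedio [APS] learn arbitrary functions of $k$ halfspaces over $\mathbb R^n$ in time $2^{\sqrt n(\log n)^{O(k)}}$. This bound is doubly exponential in $k$, and it is $2^{o(n)}$ only for $k=O(\log n/\log\log n)$. To my knowledge it is the best bound known for general halfspaces, even for intersections on the Boolean cube.

Patel and Vempala [PV] learn intersections of $k$ halfspaces *with margin $\rho$* in time $\mathrm{poly}(k,1/\rho)\,2^{O(\sqrt{n\log(1/\rho)\log k})}$. On the cube, with integer weights at most $U$, their exponent is $O(\sqrt{n\log(nU)\log k})$. General halfspaces on the cube can require $U=2^{\Omega(n\log n)}$ [Hå], so this gives no subexponential bound for them.

Klivans and Sherstov [KS] prove a statistical-query lower bound of $2^{\Omega(\sqrt n)}$ for intersections of $\sqrt n$ halfspaces on the cube.

### New results

**Theorem 1.** For every $k\ge1$, arbitrary Boolean functions of $k$ halfspaces over $\mathbb R^n$ are PAC learnable in time
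$$2^{O(k^3\sqrt n\,\log^2(kn))}.$$

**Theorem 2.** For $k\le n$, intersections of $k$ halfspaces over $\mathbb R^n$ are PAC learnable in time
$$2^{O(k^{3/2}\sqrt n\,\log^2 n)}.$$

**Theorem 3.** For integers $k\ge2$ and $B\ge1$, intersections of $k$ halfspaces with arbitrary real weights over $\{-B,\dots,B\}^n$ are PAC learnable in time
$$\mathrm{poly}(k)\cdot2^{O(\sqrt{n\log(nB)\log k})}.$$

The range of $k$ for which time $2^{o(n)}$ suffices changes as follows.

| Class (arbitrary weights) | [APS] | This paper |
|---|---|---|
| All functions, $\mathbb R^n$ | $O(\log n/\log\log n)$ | $n^{1/6}/\mathrm{polylog}\,n$ |
| Intersections, $\mathbb R^n$ | $O(\log n/\log\log n)$ | $n^{1/3}/\mathrm{polylog}\,n$ |
| Intersections, $\{0,1\}^n$ | $O(\log n/\log\log n)$ | $2^{o(n/\log n)}$ |

For $\mathrm{poly}(n)$ halfspaces on the cube, Theorem 3 has exponent $O(\sqrt n\log n)$, within a logarithmic factor of the statistical-query bound of [KS]. For constant $k$ our improvements are only polylogarithmic in the exponent: we do not improve the factor $\sqrt n$.

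Like the algorithm of [APS], those of Theorems 1 and 2 operate on real numbers. We count arithmetic operations, comparisons, square roots, and Gaussian or exponential samples. Theorem 3 holds in the Turing model.

### Method

We follow [APS] in looking for a region on which all the halfspaces are nearly constant, using Forster transforms and Gaussian guesses. The difficulty is that fixing one halfspace can undo the others. In [APS] this is handled by a hierarchy of $k$ scales with restarts, which costs $(\log n)^{O(k)}$.

We treat the halfspaces simultaneously. A maximization over sign patterns, in the spirit of Bang's plank lemma [Ba], finds either the desired region or a *flat* set, on which one of the margins barely varies.

The main new step, Proposition 11, turns flat sets into progress. They supply rescalings that increase a moment of the *product* of all the margins by a constant factor. This can happen only $O(k\log n)$ times for each added halfspace. The rescaling is related to that of Dunagan and Vempala [DV], and the case analysis was suggested by the row/column argument of Nisan and Wigderson [NW].

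Theorem 3 has an independent proof in Section 6.

## 2. Preliminaries

Let $S$ be a finite sample. Subsets of $S$ are counted with multiplicity, and $\mathbb E_X$ and $\Pr_X$ refer to a uniform point of $X\subseteq S$.

In Sections 2–5, put $d=n+1$ and replace $x$ by $(x,1)$. After slightly perturbing thresholds, each target halfspace has the form $\operatorname{sign}(w\cdot x)$ on $S$, with $w\cdot x\ne0$ for all $x\in S$.

### Biased regions suffice

A *basic set* is a Boolean combination of two inequalities $p(x)\ge0$ with $\deg p\le2$. A *$K$-region* is an intersection of at most $K$ basic sets.

**Lemma 4.** Let $K\ge d$ be independent of $|S|$. Suppose a randomized procedure, given any sample $S$ labeled by a target in the class, runs in time $\mathrm{poly}(|S|,K)$. Suppose that with probability at least $1/K$ it outputs a $K$-region containing at least $|S|/K$ sample points, at least $3/4$ of which have the same label. Then the class is PAC learnable in time $\mathrm{poly}(K)$.

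*Proof.* Predict the majority label inside the region and the majority label outside it. For a successful run, this has accuracy at least $1/2+1/(4K)$ on $S$. Run the procedure $O(K)$ times and keep the best hypothesis.

Basic sets have VC dimension $O(d^2)$, so these hypotheses lie in a class of VC dimension $O(d^2K\log K)$ [BEHW]. By uniform convergence [SB, Theorem 6.8], a sample of size $\mathrm{poly}(K)$ gives true accuracy at least $1/2+1/(8K)$ with probability $9/10$.

Finally, boosting [Sc, Fr] converts a distribution-free weak learner with advantage $\gamma$ and time $T$ into a PAC learner with time $\mathrm{poly}(T,1/\gamma,1/\varepsilon,\log(1/\delta))$. ∎

### Frames

A *frame* for a halfspace $h$ on $X$ consists of a matrix $A\in\mathbb R^{d\times d}$ and a unit vector $\omega$ such that, for every $x\in X$, the number $\omega\cdot Ax$ is nonzero and has sign $h(x)$. Write
$$\phi(x)=\frac{Ax}{\|Ax\|},\qquad u(x)=\omega\cdot\phi(x)\in[-1,1].$$
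The algorithm knows $A$ and $\phi$. The vector $\omega$ and the signed margin $u$ appear only in the analysis. Different halfspaces will have different frames.

We use the algorithmic Forster transform of Diakonikolas, Tzamos and Kane [DTK], in the form stated in [APS, §2.3].

> Given a finite multiset $X\subseteq\mathbb R^d\setminus\{0\}$, a randomized algorithm running in time $\mathrm{poly}(|X|,d)$ finds, with probability at least $1/2$, a subspace $V\ne0$ and an invertible linear map $F:V\to V$ such that $|X\cap V|\ge|X|\dim V/d$ and
> $$\mathbb E_{X\cap V}\big(v\cdot Fx/\|Fx\|\big)^2\ge\frac1{2\dim V}\quad\text{for every unit }v\in V.$$

**Lemma 5 (new frame).** In time $\mathrm{poly}(|X|,d)$, with probability at least $1/2$, we can find a set $X'\subseteq X$ and the matrix of a frame for $h$ on $X'$ such that
$$|X'|\ge|X|/d,\qquad \Pr_{X'}\Big[|u|\ge\frac1{2\sqrt d}\Big]\ge\frac1{4d}.$$
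The set $X'$ is the intersection of $X$ with a basic set.

*Proof.* Let $\Pi$ be the orthogonal projection onto $V$. Take $X'=X\cap V$, $A=F\Pi$, and $\omega$ the normalization of $F^{-\top}\Pi w$. This vector is nonzero because $w\cdot x\neq0$ on $X'$. The set $V=\{x:-\|x-\Pi x\|^2\ge0\}$ is basic. Finally,
$$\frac1{2d}\le\mathbb E_{X'}u^2\le\frac1{4d}+\Pr_{X'}\Big[|u|\ge\frac1{2\sqrt d}\Big].\qquad∎$$

## 3. Probes

Fix a nonempty $Z\subseteq S$, frames $(A_i,\omega_i)$ on $Z$ for $i=1,\dots,j$, and a *strength* $\lambda\ge2\ln(2j)$.

Draw independent vectors $g_i\sim N(0,\lambda I)$ and independent exponential variables $\zeta_i$ of mean 1. A *probe* of $Z$ is the random set
$$R=\{x\in Z:\ g_i\cdot\phi_i(x)+\zeta_i\ge3\lambda\text{ for all }i\le j\}.$$
Each condition has the form $g\cdot Ax\ge c\|Ax\|$, which defines a basic set for either sign of $c$. Put
$$\xi=e^{-8j\lambda}/64,$$
and call $R$ *large* if $|R|\ge\xi|Z|$.

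For $\theta\in[-\lambda,\lambda]^j$, let $\nu_\theta$ be the probability distribution on $Z$ proportional to $e^{\theta\cdot u(x)}$, where $u=(u_1,\dots,u_j)$. The next lemma says that a probe imitates any one of these unknown distributions with probability at least $\xi$.

**Lemma 6.** Let $T:Z\to[0,\infty)$ and $\alpha>0$ satisfy $\mathbb E_{\nu_\theta}T\le\alpha$. With probability at least $\xi$, the probe $R$ is large and $\mathbb E_RT\le4\alpha$.

*Proof.* Let $\mathbb P$ be the law of the probe's randomness. Let $\mathbb Q$ be the same law, except that $g_i\sim N(\theta_i\omega_i,\lambda I)$.

Fix $x$ and $i$. Under $\mathbb Q$, the variable $y=g_i\cdot\phi_i(x)$ has law $N(b,\lambda)$, where $b=\theta_iu_i(x)\in[-\lambda,\lambda]$. The $i$th condition holds with probability $\mathbb E\min(1,e^{y-3\lambda})$. This is at most $e^{b-5\lambda/2}$, and it is at least
$$\mathbb E\big[e^{y-3\lambda}\mathbf 1_{y\le3\lambda}\big]
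=e^{b-5\lambda/2}\Pr[N(b+\lambda,\lambda)\le3\lambda]
\ge e^{b-5\lambda/2}(1-e^{-\lambda/2}).$$
Since $je^{-\lambda/2}\le1/2$, multiplying over $i$ gives
$$p(x)/2\le\mathbb Q[x\in R]\le p(x),\qquad\text{where } p(x)=e^{\theta\cdot u(x)-5j\lambda/2}\ge\sigma:=e^{-7j\lambda/2}.$$

Consider the random variable
$$J=\frac1{|Z|}\sum_{x\in R}\Big(1-\frac{T(x)}{4\alpha}\Big)\le\frac{|R|}{|Z|}\le1.$$
As $p$ is proportional to $\nu_\theta$, we have $\mathbb E_{\mathbb Q}J\ge(\frac12-\frac14)\mathbb E_Zp\ge\sigma/4$. Hence the event $\mathcal E=\{J\ge\sigma/8\}$ has $\mathbb Q(\mathcal E)\ge\sigma/8$. On this event $R$ is large and $\mathbb E_RT\le4\alpha$.

Finally, $\mathbb E_{\mathbb P}(d\mathbb Q/d\mathbb P)^2=e^{\|\theta\|_2^2/\lambda}\le e^{j\lambda}$. By Cauchy–Schwarz, $\mathbb P(\mathcal E)\ge\mathbb Q(\mathcal E)^2e^{-j\lambda}\ge\xi$. ∎

Put $\tau=1/(120\sqrt d)$. We call a nonempty set $R$:

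- *pure* if there are signs $s_1,\dots,s_j$ such that all but a $1/(8d^2)$ fraction of $R$ satisfies $s_iu_i(x)\ge\tau$ for every $i\le j$;
- *flat for frame $i$* if $d\,\mathbb E_R(u_i-c)^2+c^2\le1/300$ for some $c\in\mathbb R$.

**Lemma 7 (pure or flat).** Let $j\le k$, $\eta=\tau^2/(kd)$ and $\lambda=\tau^{-1}\ln(1/\eta)$. With probability at least $\xi$, a probe is large and is either pure or flat for some frame.

*Proof.* Choose $\theta\in\{-\lambda,0,\lambda\}^j$ maximizing
$$e^{-2\tau\|\theta\|_1}\,\mathbb E_Ze^{\theta\cdot u},$$
and put $\nu=\nu_\theta$.

Suppose first that every coordinate is nonzero, say $\theta_i=s_i\lambda$. Replacing $\theta_i$ by $0$ cannot increase the objective, so $\mathbb E_\nu e^{-\lambda s_iu_i}\le e^{-2\lambda\tau}$. Markov's inequality gives $\nu(s_iu_i<\tau)\le e^{-\lambda\tau}=\eta$. Apply Lemma 6 to the indicator that $s_iu_i<\tau$ for some $i$, with $\alpha=k\eta$. Since $4k\eta\le1/(8d^2)$, the resulting set is pure.

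Otherwise some $\theta_i=0$. Comparing with $\theta_i=\pm\lambda$ gives $\mathbb E_\nu e^{\pm\lambda u_i}\le e^{2\lambda\tau}$. Therefore $\nu(|u_i|>3\tau)\le2\eta$, and
$$\mathbb E_\nu u_i^2\le9\tau^2+2\eta\le11\tau^2.$$
Apply Lemma 6 to $T=u_i^2$. Since $44d\tau^2<1/300$, the resulting set is flat, with $c=0$. ∎

For intersections we use a cheaper probe with a single frame.

**Lemma 8 (negative or flat).** Let $j=1$, $\ell\ge3$, $a=50\sqrt{\ell(d+\ell)}$ and $\lambda=3a$. With probability at least $\xi$, a probe $R$ is large and at least one of the following holds:

1. $\Pr_Z[u<0]\le e^{-\ell}$;
2. $\Pr_R[u<0]\ge3/4$;
3. $R$ is flat.

*Proof.* If item 1 holds, apply Lemma 6 with $T=0$. Otherwise the convex function $\Lambda(s)=\ln\mathbb E_Ze^{-su}$ satisfies $\Lambda(0)=0$ and $\Lambda(a)\ge-\ell$. Hence $\Lambda'(a)\ge-\ell/a$. Under $\nu_{-s}$, the margin $u$ has mean $-\Lambda'(s)$ and variance $\Lambda''(s)$.

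If $\Lambda'(2a)\ge3/a$, then $\Lambda(3a)\ge\Lambda(2a)+3$. Since $e^{-3au}\le e^{-2au}$ for $u>0$,
$$\nu_{-3a}(u>0)\le e^{\Lambda(2a)-\Lambda(3a)}\le e^{-3}<1/16.$$
Lemma 6 with $T=\mathbf 1_{u>0}$ gives item 2.

If $\Lambda'(2a)<3/a$, then $|\Lambda'|\le\ell/a$ on $[a,2a]$. By the mean value theorem, some $s\in[a,2a]$ has $\Lambda''(s)\le2\ell/a^2$. Put $c=-\Lambda'(s)$ and apply Lemma 6 to $\nu_{-s}$ and $T=(u-c)^2$. The resulting set satisfies
$$d\,\mathbb E_R(u-c)^2+c^2\le\frac{8\ell d+\ell^2}{a^2}\le\frac8{2500}<\frac1{300}.\qquad∎$$

## 4. Turning flat sets into larger margins

Suppose the frames are defined on $X$. For a nonempty $R\subseteq X$ and an index $i$, let $\bar\phi$ and $\Gamma$ be the mean and covariance matrix of $\phi_i$ on $R$. Define
$$\Sigma=\Gamma+\frac1d\bar\phi\bar\phi^\top,\qquad\kappa=\frac1{40d},\qquad P=I-\kappa(\Sigma+\kappa I)^{-1}.$$
Then $0\preceq P\preceq I$ and $P\preceq\Sigma/\kappa$. We call $(R,i)$ a *candidate* and associate with it
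$$q(x)=\phi_i(x)^\top P\phi_i(x)\quad(x\in X),\qquad q^*=\omega_i^\top P\omega_i.$$
The algorithm can compute $P$ and $q$, but not $q^*$. Comparing $q(x)$ with a constant is a quadratic inequality in $x$.

**Lemma 9.** At least half of the points of $R$ have $q(x)\ge9/10$. If $R$ is flat for frame $i$, then $q^*\le3/10$.

*Proof.* The matrix $\Sigma+\kappa I$ dominates both $\Gamma$ and $\bar\phi\bar\phi^\top/d$. Therefore
$$\mathbb E_R(1-q)=\kappa\operatorname{tr}\big((\Sigma+\kappa I)^{-1}\Gamma\big)+\kappa\,\bar\phi^\top(\Sigma+\kappa I)^{-1}\bar\phi\le2\kappa d=\frac1{20}.$$
Markov's inequality gives the first claim.

For the second, let $c$ witness flatness and put $\bar u=\mathbb E_Ru_i$. Using $\bar u^2\le2(\bar u-c)^2+2c^2$ and $d\ge2$,
$$q^*\le\frac{\omega_i^\top\Sigma\omega_i}{\kappa}=40\big(d\operatorname{Var}_Ru_i+\bar u^2\big)\le40\big(d\,\mathbb E_R(u_i-c)^2+2c^2\big)\le\frac{80}{300}<\frac3{10}.\qquad∎$$

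Given $0\preceq Q\preceq I$, compute a Cholesky factorization $M^\top M=I-Q/11$. To *rescale* a frame by $Q$ is to replace $(A,\omega)$ by
$$\big(MA,\ M^{-\top}\omega/\|M^{-\top}\omega\|\big).$$
This is again a frame for the same halfspace.

**Lemma 10.** If $\phi(x)^\top Q\phi(x)-\omega^\top Q\omega\ge1/5$, the rescaled margin satisfies $|u'(x)|\ge e^{1/220}|u(x)|$.

*Proof.* Write $y=\phi(x)^\top Q\phi(x)$ and $z=\omega^\top Q\omega\le1$. Since $(I-Q/11)^{-1}\preceq I+Q/10$,
$$\frac{u(x)^2}{u'(x)^2}=\|M\phi(x)\|^2\,\|M^{-\top}\omega\|^2\le\Big(1-\frac y{11}\Big)\Big(1+\frac z{10}\Big)\le e^{-(y-z)/11+z/110}\le e^{-1/110}.\qquad∎$$

Thus rescaling by $P$ improves every point with $q\ge q^*+1/5$, and rescaling by $I-P$ improves every point with $q\le q^*-1/5$.

We now eliminate the flat alternative from Lemmas 7 and 8. Fix $j$ target halfspaces and a strength $\lambda$, with $\xi$ as above. Suppose certain triples $(Z,R,\text{frames})$ are declared *terminal*, so that the following holds.

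> **(∗)** For every nonempty $Z\subseteq S$ and all frames on $Z$ for these halfspaces, with probability at least $\xi$ a probe $R$ is large, and either the triple is terminal or $R$ is flat for some frame.

The algorithm does not need to recognize terminal triples or flat sets.

**Proposition 11.** Assume (∗). Given frames on $X_0$ and a penalty function $\pi:X_0\to[0,\infty)$, define
$$W(x)=\prod_{i=1}^j|u_i(x)|^{440}-\pi(x).$$
Suppose $\mathbb E_{X_0}W\ge\Phi_0>0$, and let $t=\lfloor\log_{3/2}(1/\Phi_0)\rfloor+1$.

There is a procedure that uses only $X_0$, the matrices $A_i$, $\lambda$ and $\Phi_0$, and runs in time $\mathrm{poly}(|X_0|,d,t,1/\xi)$. With probability at least $\xi^{O(t)}$, it outputs a terminal triple with $R\subseteq Z\subseteq X_0$ and
$$|R|\ge\xi^{O(t)}|X_0|,\qquad\mathbb E_Z\pi\le2.$$
Both $Z$ and $R$ are given as intersections of $X_0$ with $O(t/\xi)$-regions.

*Proof.* The procedure runs for at most $t$ rounds. It maintains a set $X$, initially $X_0$, and frames on $X$. The function $W$ always refers to the current frames, while $\pi$ stays fixed.

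**One round.** Call a candidate *low* if $q(x)\le1/2$ for at least half of the points of $X$. Start with $Z=X$, and repeat the following while $|Z|\ge|X|/2$.

1. Draw $\lceil\xi^{-2}\rceil$ independent probes of $Z$. For every large probe $R$ and every $i\le j$, form the candidate $(R,i)$.
2. If none of these candidates is low, exit the loop.
3. Otherwise select a low candidate and remove the *piece* $C=\{x\in Z:q(x)\ge9/10\}$ from $Z$.

By Lemma 9, each piece has size at least $|R|/2\ge\xi|X|/4$. So the loop has at most $3/\xi$ iterations.

Next choose uniformly from the following options.

- **Stop.** Output one of the large probes $R$, together with the set $Z$ from which it was drawn and the current frames.
- **Continue.** Replace $X$ by a nonempty set $X'$ that is a piece, the final $Z$, or one of $\{x\in X:q\le1/2\}$ and $\{x\in X:q>1/2\}$ for some candidate. Either keep the frames, or rescale frame $i$ by $P$ or by $I-P$ for some candidate $(R,i)$.

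Since $j\le1/\xi$ and $\xi\le1/64$, there are $\xi^{-O(1)}$ options. Every set involved is cut out of $X$ by $O(1/\xi)$ basic sets.

Suppose $\Phi:=\mathbb E_XW>0$. Call an option *good* if it stops at a terminal triple, or if it continues with a set $X'$ and new weight $W'$ such that
$$\mathbb E_{X'}W'\ge\frac32\Phi,\qquad\sum_{X'}W'\ge\frac\xi4\sum_XW.\tag{1}$$

**A good option exists with probability at least $1/2$.** Conditional on the past, an iteration fails to draw a probe as in (∗) with probability at most $e^{-1/\xi}$. So with probability at least $1-3e^{-1/\xi}/\xi\ge1/2$, every iteration draws one. Assume this happens and that no stop option is terminal.

We find a set $Y\subseteq X$ with $|Y|\ge|X|/2$, partitioned into *blocks* of size at least $\xi|X|/4$. For each block, one of the available rescalings will satisfy the hypothesis of Lemma 10 at every point of that block. There are three cases.

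- **(a)** Some selected low candidate has $q^*>7/10$. Take the single block $Y=\{x\in X:q\le1/2\}$ and rescale by $I-P$.
- **(b)** Every selected candidate has $q^*\le7/10$, and the loop ends with $|Z|<|X|/2$. Take $Y=X\setminus Z$, with the pieces as blocks. For each piece, rescale by the matrix $P$ that defined it.
- **(c)** Neither case applies. Then the loop ended because its last iteration had no low candidate. That iteration drew a large flat probe, which by Lemma 9 gives a candidate with $q^*\le3/10$. This candidate is not low, so $Y=\{x\in X:q>1/2\}$ contains more than half of $X$. Take $Y$ as a single block and rescale by $P$.

In every case, each block is an available choice of $X'$, and so is $X\setminus Y$ if it is nonempty.

Suppose $\sum_YW\ge\frac14\sum_XW$. Then some block $C$ has $\mathbb E_CW\ge\Phi/4$. By Lemma 10, its rescaling multiplies $\prod_i|u_i|^{440}$ by at least $e^2$ on $C$. Since $\pi\ge0$, we get $W'\ge e^2W$ on $C$. Thus
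$$\mathbb E_CW'\ge e^2\Phi/4>\tfrac32\Phi.$$
Together with $|C|\ge\xi|X|/4$, this gives (1).

Otherwise $\sum_{X\setminus Y}W>\frac34\sum_XW>0$. Since $|X\setminus Y|\le|X|/2$, the set $X'=X\setminus Y$ with unchanged frames satisfies (1). This proves that a good option exists.

**Conclusion.** Each round chooses a good option with conditional probability at least $\xi^{O(1)}$. Suppose all choices are good. Since $W\le1$, the first inequality in (1) allows at most $t-1$ continuations. The procedure therefore stops at a terminal triple.

In the last round, the second inequality in (1) gives
$$|X|\ge\sum_XW\ge(\xi/4)^{t}\,\Phi_0|X_0|.$$
We also have $|R|\ge\xi|X|/2$ and $\Phi_0\ge(2/3)^t$. Hence $|R|\ge\xi^{O(t)}|X_0|$.

Finally, $\mathbb E_XW>0$ implies $\mathbb E_X\pi\le1$. The output set $Z$ has $|Z|\ge|X|/2$, so $\mathbb E_Z\pi\le2$. ∎

## 5. Learning over $\mathbb R^n$

### Proof of Theorem 1

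Let $h_1,\dots,h_k$ be the target halfspaces, and take $\lambda=O(\sqrt d\log(kd))$ from Lemma 7. We construct sets
$$S=S_0\supseteq S_1\supseteq\dots\supseteq S_k,$$
where $S_j$ is pure for some frames for $h_1,\dots,h_j$.

At stage $j$, apply Lemma 5 to $S_{j-1}$. This gives a set $X_0$ with $|X_0|\ge|S_{j-1}|/d$ and a frame for $h_j$. Keep the existing frames for $h_1,\dots,h_{j-1}$.

By purity of $S_{j-1}$, at most a $1/(8d)$ fraction of $X_0$ has $|u_i|<\tau$ for some $i<j$. At least a $1/(4d)$ fraction has $|u_j|\ge\tau$. Hence
$$\mathbb E_{X_0}\prod_{i\le j}|u_i|^{440}\ge\Phi_0:=\frac{\tau^{440k}}{8d}.$$

Declare a triple terminal if $R$ is pure. Lemma 7 gives (∗). Apply Proposition 11 with $\pi=0$, and let $S_j=R$, with the output frames.

At every stage,
$$t=O(k\log d),\qquad\ln(1/\xi)=O(k\sqrt d\log(kd)).$$
There are $k$ stages. So for some
$$K=\exp\big(O(k^3\sqrt d\,\log d\,\log(kd))\big),$$
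all stages succeed with probability at least $1/K$. In that event $|S_k|\ge|S|/K$, and $S_k$ is cut out of $S$ by a $K$-region. The running time is $\mathrm{poly}(|S|,K)$.

Since $S_k$ is pure, at least $3/4$ of its points have the same values of $h_1,\dots,h_k$, and therefore the same label. Lemma 4 completes the proof. ∎

### Proof of Theorem 2

Here each stage uses only one frame, and the penalty protects the earlier halfspaces. Put
$$\Phi_0=\frac{\tau^{440}}{8d},\qquad G=1+\frac{2d}{\Phi_0},\qquad\beta_j=\frac{G^{\,j-k}}4,\qquad\ell=\ln\frac1{\beta_0}.$$
Then $3\le\ell=O(k\log d)$. Use the probe of Lemma 8, and declare a triple terminal if item 1 or item 2 of that lemma holds. Then (∗) holds.

We maintain the invariant that at most a $\beta_j$ fraction of $S_j$ violates one of $h_1,\dots,h_j$. It is vacuous for $S_0=S$.

At stage $j$, apply Lemma 5 to $S_{j-1}$ to obtain $X_0$ and a frame for $h_j$. Then $\mathbb E_{X_0}|u|^{440}\ge2\Phi_0$. Call a point *bad* if it violates some $h_i$ with $i<j$. At most a $d\beta_{j-1}$ fraction of $X_0$ is bad. With
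$$\pi(x)=\frac{\Phi_0}{d\beta_{j-1}}\,\mathbf 1[x\text{ is bad}],$$
we therefore have $\mathbb E_{X_0}(|u|^{440}-\pi)\ge\Phi_0$.

Apply Proposition 11 to this single frame. Then toss a fair coin, and either output $R$ and halt, or set $S_j=Z$ and continue. If the proposition succeeds, at least one of these two actions is correct:

- If item 2 of Lemma 8 holds, at least $3/4$ of $R$ violates $h_j$ and so has label $-1$.
- If item 1 holds, then, since $\mathbb E_Z\pi\le2$, the fraction of $Z$ violating one of $h_1,\dots,h_j$ is at most
$$\frac{2d\beta_{j-1}}{\Phi_0}+\beta_0\le G\beta_{j-1}=\beta_j.$$

If all $k$ stages continue, output $S_k$. As $\beta_k=1/4$, at least $3/4$ of its points have label $+1$.

At every stage $t=O(\log d)$. For $k\le n$,
$$\ln(1/\xi)=O\big(\sqrt{\ell(d+\ell)}\big)=O(\sqrt{kd}\,\log d).$$
So Lemma 4 applies with $K=\exp(O(k^{3/2}\sqrt d\log^2d))$. ∎

## 6. Integer examples: proof of Theorem 3

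As in [PV], we draw a few negative examples, hope that they violate the same halfspace, and compare them with many positive examples. The volume argument of [PV] requires a margin. We replace it by Chow's argument [Ch] that a threshold set is determined by its size and its sum, followed by a hybrid argument [Ya].

Define $\operatorname{Sep}(x_1,\dots,x_L;y_1,\dots,y_m)$ to be 1 if some affine function is negative on every $x_i$ and nonnegative on every $y_i$, and 0 otherwise. It is computable in polynomial time by linear programming.

**Lemma 12.** If all $L+m$ arguments are drawn independently from one distribution on $\{-B,\dots,B\}^n$, then
$$\Pr[\operatorname{Sep}=1]\le(2LB+1)^n\Big/\binom{L+m}L.$$

*Proof.* Fix points $z_1,\dots,z_{L+m}$, with repetitions allowed. Call an index set $I$ of size $L$ *separable* if some affine function $a$ is negative at $z_i$ exactly for $i\in I$.

Distinct separable sets have distinct sums. Indeed, suppose $I\ne I'$ had equal sums. Then $I\setminus I'$ and $I'\setminus I$ would have the same positive size and the same sum. The function $a$ separating $I$ would give
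$$0>\sum_{i\in I\setminus I'}a(z_i)=\sum_{i\in I'\setminus I}a(z_i)\ge0,$$
a contradiction.

All the sums lie in $\{-LB,\dots,LB\}^n$, so there are at most $(2LB+1)^n$ separable sets. For independent, identically distributed points, all index sets of size $L$ are equally likely to be separable. The bound follows. ∎

Let $f$ be the target intersection and $\mathcal D$ the example distribution. Put
$$H=n\log_2(2nB),\quad L=\Big\lceil\sqrt{H/\log_2k}\Big\rceil,\quad m=2kL\,2^{\lceil3H/L\rceil},\quad\Delta=\frac{k^{-L}}{2L}.$$
Since $L\le H\le2n^2B$, we have $(2LB+1)^n\le2^{3H}$.

We construct a weak learner with advantage $\Omega(\Delta)$. Let $r=\Pr_{\mathcal D}[f=1]$. If $r\notin[1/4,3/4]$, a constant hypothesis suffices. Otherwise let $\mathcal D_+$ and $\mathcal D_-$ be $\mathcal D$ conditioned on each label.

For $0\le s\le L$, let $p_s$ be the probability that $\operatorname{Sep}=1$ when $x_1,\dots,x_s$ come from $\mathcal D_-$ and all other arguments come from $\mathcal D_+$, independently. Lemma 12 gives
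$$p_0\le2^{3H}(L/m)^L\le(2k)^{-L}.$$
Some target halfspace is violated with probability at least $1/k$ under $\mathcal D_-$, and it is satisfied by every positive example. Hence $p_L\ge k^{-L}$, and so $(p_L-p_0)/L\ge\Delta$.

Choose $s$ uniformly from $\{1,\dots,L\}$. Draw $x_1,\dots,x_{s-1}$ from $\mathcal D_-$, and draw $x_{s+1},\dots,x_L,y_1,\dots,y_m$ from $\mathcal D_+$. Define
$$\psi(x)=\operatorname{Sep}(x_1,\dots,x_{s-1},x,x_{s+1},\dots,x_L;y_1,\dots,y_m).$$
The gap $\gamma=\mathbb E_{\mathcal D_-}\psi-\mathbb E_{\mathcal D_+}\psi$ is at most 1. By telescoping, its expectation is $(p_L-p_0)/L\ge\Delta$. Thus $\gamma\ge\Delta/2$ with probability at least $\Delta/2$.

In that event, the hypothesis $h=1-2\psi$ satisfies
$$\mathbb E[fh]+|\mathbb Ef|\ge\operatorname{Cov}(f,h)=4r(1-r)\gamma\ge\Delta/3.$$
So one of $h$, $+1$ and $-1$ has correlation at least $\Delta/6$ with $f$.

The weak learner generates $O(1/\Delta)$ independent hypotheses $h$ from a pool of $O((m+L)/\Delta)$ examples and adds the two constants. If the pool has too few examples of either label, it keeps only the constants. When $r\in[1/4,3/4]$, this happens with probability at most $1/100$.

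It then selects the best hypothesis on $\mathrm{poly}(1/\Delta)$ fresh examples. By Hoeffding's inequality, with overall probability at least $9/10$ the result has advantage $\Omega(\Delta)$.

Each of $m$, $1/\Delta$, $n$ and $\log B$ is at most $\mathrm{poly}(k)\,2^{O(\sqrt{H\log k})}$. Boosting proves Theorem 3. ∎
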